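\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\Ec{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\Lc{\mathcal{L}}
\def\Mc{\mathcal{M}}
\def\Zc{\mathcal{Z}}
\def\eps{\varepsilon}
\def\1{\mathbf{1}}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\conv}{conv}

\title{Equilibrium payoffs of continuous-time repeated games\\ with any number of players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

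\begin{abstract}
We consider repeated games in which hidden actions control the drift of a public Brownian signal. For two players, and under identifiability assumptions, Sannikov described the set of perfect public equilibrium payoffs by an equation for the curvature of its boundary. We determine this set, up to its relative boundary, for any number of players, at every discount rate, and with no assumption on how actions affect the drift. The answer is given by the largest solution of a second order differential inequality for the support function. We first view continuation payoffs as contracts generated by a forward equation with piecewise constant sensitivities, under which best responses are explicit. We then show that the restriction to such contracts loses at most boundary points. The proof combines an auxiliary Principal's problem with a rescaling which turns approximate state constraints into exact ones. An example shows that with three players the equilibrium payoff set need not be closed.
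\end{abstract}

\section{Introduction}

Repeated games with imperfect public monitoring model long-run relationships, such as partnerships and cartels, in which all parties see a noisy signal of each other's actions. The basic question is which payoffs can be sustained in a perfect public equilibrium (PPE). In discrete time, Abreu, Pearce and Stacchetti \cite{APS} identify the payoff set as the largest bounded fixed point of an operator on sets, and sharper descriptions are available in the limit of patient players, see Fudenberg, Levine and Maskin \cite{FLM} and Fudenberg and Levine \cite{FL}. In this paper we study the continuous-time Brownian model at a fixed discount rate.

\vspace{0.5em}

The model is due to Sannikov \cite{San07}, who showed that the boundary of the payoff set is governed by an ordinary differential equation, the optimality equation. He assumes two players, finitely many actions, pairwise identifiability of deviations, and a further condition on best responses or on the signal; see also Hashimoto \cite{Has}. His proof follows curves in the plane. Bernard and Frei \cite{BF} formulate the model for any number of players and prove a folk theorem, which concerns vanishing discount rates. Bernard \cite{Ber} adds Poisson signals to the two-player characterization. To our knowledge, the characterization at a fixed discount rate has remained open for three or more players.

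\vspace{0.5em}

Our main contribution is such a characterization. It holds for any number of players, any discount rate $r$, and arbitrary compact action sets, and it needs neither identifiability nor full dimensionality. Its form is simplest when each player controls a separate block of coordinates of the signal. Let $g(a)$ be the vector of stage payoffs, and let $c^i(a)$ be the smallest exposure to the signal which deters player $i$ from deviating from the profile $a$. Then the support function of the equilibrium payoff set is the largest support function $h$ such that
\begin{equation}\label{intro}
h(p)\le\sup_a\bigg\{p\cdot g(a)-\frac r2\sum_{i=1}^N\frac{c^i(a)^2}{\partial^2_{ii}h(p)}\bigg\}\quad\mbox{for almost every }p\in\R^N.
\end{equation}
For a general signal, a similar inequality always describes the limits of payoffs of $\eps$-equilibria. Exact equilibria are then obtained by at most $N$ reductions of dimension, of the kind used by Fudenberg, Levine and Takahashi \cite{FLT} for patient players. In particular, we determine when approximate and exact equilibria lead to the same closed set of payoffs. These two sets are studied for finite horizon games by Feinstein, Rudloff and Zhang \cite{FRZ}, and the question of their equality is raised in that setting by Qiao and Zhang \cite{QZ}.

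\vspace{0.5em}

Our starting point is the method of Cvitani\'c, Possama\"i and Touzi \cite{CPT} for Principal-Agent problems, which builds on Sannikov \cite{San08} and was extended to several agents by \'Elie and Possama\"i \cite{EP}. One keeps only the contracts generated by a controlled forward equation, for which optimal actions maximize a Hamiltonian. One is then left with a standard control problem, and with proving by approximation that nothing was lost. In a repeated game there is no Principal to make a final payment, so the forward process has to remain bounded forever. This formulation of equilibria is known from \cite{San07,BF}. It is a problem of stochastic viability in the sense of Aubin and Da Prato \cite{AD} and Buckdahn, Peng, Quincampoix and Rainer \cite{BPQR}, close to the target problems of Soner and Touzi \cite{ST}. For related equations on sets or support functions, see also Faingold and Sannikov \cite{FS} and \.I\c{s}eri and Zhang \cite{IZ}.

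\vspace{0.5em}

The obstacle is that our control set is neither bounded nor convex. Compactness arguments produce relaxed controls, which correlate the actions afresh at every instant, as in Staudigl and Steg \cite{SS}. These are not strategies of the game. Approximating them by strategies violates the state constraint with small probability, and the equilibrium is then lost. The gap is real, as Section \ref{sec:example} shows.

\vspace{0.5em}

The intuition for our solution is as follows. We introduce a fictitious Principal who pays for the distance from the promised payoffs to a candidate set $K$, and we show that her value is zero. We then shrink one of her nearly optimal contracts by a factor $\lambda<1$ and speed up time by $\lambda^{-2}$. This leaves the sensitivities, and hence the incentives, unchanged. It creates a safety margin of order $1-\lambda$, at the price of a drift error of the same order. The margin therefore lasts, with probability at least one half, for a time which does not depend on $\lambda$. Before it is used up we stop, and start again with a new $\lambda$ and a new contract. The promises may approach the boundary of $K$, but they do not reach it in finite time.

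\vspace{0.5em}

The paper is organized as follows. Section \ref{sec:model} describes the game. Section \ref{sec:main} introduces the restricted contracts and states the main theorem, which is proved in Sections \ref{sec:upper} and \ref{sec:lower}. Special cases and examples are given in Section \ref{sec:special}, and Section \ref{sec:concl} concludes.

\vspace{0.5em}

\noindent{\bf Notation}: Coordinates of vectors and rows of matrices carry superscripts. For matrices of the same size, $x\!:\!y:={\rm Tr}[x^\top y]$ and $|x|^2:=x\!:\!x$. For a convex set $K$, we write $\aff K$ for its affine hull, $\ri K$ for its relative interior, $d_K$ for the distance to $K$, and $h_K(p):=\sup_{y\in K}p\cdot y$ for its support function. We use two classical facts, see \cite[Theorem A.2 and Lemma A.3]{CIL}. By Alexandrov's theorem, a finite convex function $h$ has a second order Taylor expansion at almost every point, whose matrix we denote by $D^2h$. By Jensen's lemma, if a semiconvex function $f$ has a strict local maximum at $x$, then every neighborhood of $x$ contains a set of positive measure, at each point of which $f$ plus some linear function has a local maximum.

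\section{The repeated game}\label{sec:model}

\subsection{Public signal and strategies}

There are $N\ge2$ players with a common discount rate $r>0$. Player $i$ has a non-empty compact metric action set $A^i$, and $A:=\prod_iA^i$. The expected stage payoffs and the drift of the signal are continuous maps
$$
g:A\longrightarrow\R^N,\qquad\mu:A\longrightarrow\R^d.
$$
We set $L:=\max|g|$ and $c:=4\max|\mu|^2$.

A {\it public profile} consists of a filtered probability space $(\Omega,\Fc,\F,\P)$ satisfying the usual conditions, a $d$-dimensional $\F$-Brownian motion $W$, and a progressively measurable $A$-valued process $\alpha$. The public signal is
$$
X_t=\int_0^t\mu(\alpha_s)ds+W_t.
$$
The filtration $\F$ is the public information, and may contain public randomization besides $X$. The {\it continuation payoff} is the c\`adl\`ag process
$$
Y_t:=\E\bigg[\int_t^\infty re^{-r(s-t)}g(\alpha_s)ds\,\bigg|\,\Fc_t\bigg]\in\conv g(A),
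$$
and the {\it payoff} of the profile is $\E[Y_0]$.

\subsection{The players' problem}

A deviation of player $i$ is a progressively measurable $A^i$-valued process $\beta$. It changes the law of the signal through the stochastic exponential $\Lambda^\beta$ of $\int(\mu(\beta,\alpha^{-i})-\mu(\alpha))\cdot dW$, which satisfies
\begin{equation}\label{moments}
\E\big[(\Lambda_t^\beta)^2\big]\le e^{ct},\qquad\E\big[1/\Lambda_t^\beta\big]\le e^{ct}.
\end{equation}
The continuation payoff of the deviating player is
$$
J^i_t(\beta):=\E\bigg[\int_t^\infty re^{-r(s-t)}\frac{\Lambda_s^\beta}{\Lambda^\beta_t}\,g^i(\beta_s,\alpha_s^{-i})ds\,\bigg|\,\Fc_t\bigg].
$$

\begin{Definition}
A public profile is a {\rm PPE} if $J_t^i(\beta)\le Y^i_t$ a.s. for all $t$, $i$ and $\beta$. For $\eps\ge0$, it is an $\eps$-equilibrium if $\E[J_0^i(\beta)]\le\E[Y_0^i]+\eps$ for all $i$ and $\beta$. We denote by $\Ec$ the set of {\rm PPE} payoffs, and by $\Ec^{\rm ap}$ the set of limits of payoffs of $\eps_n$-equilibria with $\eps_n\to0$.
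\end{Definition}

\noindent{\bf Comments on the model}
\begin{itemize}
\item[(i)] With finite action sets, this is the pure strategy game of \cite{San07}. Mixed actions are covered by taking for $A^i$ a simplex and extending $g$ and $\mu$ multilinearly.
\item[(ii)] The upper bounds below allow any public randomization. The equilibria that we construct use only $X$ and one additional scalar Brownian motion, whose law no player can affect.
\item[(iii)] We do not assume that the stage game has a Nash equilibrium in $A$, so $\Ec$ may be empty.
\end{itemize}

\section{Reduction to a differential inequality}\label{sec:main}

\subsection{Family of restricted contracts}

For $a\in A$ and a matrix of sensitivities $z\in\R^{N\times d}$, define the regret of player $i$ by
$$
\Delta^i(a,z):=\max_{b\in A^i}\Big\{g^i(b,a^{-i})-g^i(a)+z^i\big(\mu(b,a^{-i})-\mu(a)\big)\Big\}\ge0.
$$
This function is continuous. We say that $z$ {\it enforces} $a$ if all regrets vanish. Thus $0$ enforces $a$ exactly when $a$ is a Nash equilibrium of the stage game. For closed $C\subset A$, we introduce the closed set
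$$
\Zc_C:=\big\{(a,z):\ a\in C,\ z\mbox{ enforces }a\big\}.
$$
Given a public profile, consider the forward equation
\begin{equation}\label{forward}
dY_t=r\big(Y_t-g(\alpha_t)\big)dt+rZ_tdW_t+dM_t,
\end{equation}
where $Z$ is progressively measurable with locally square integrable paths, and $M$ is a c\`adl\`ag local martingale with $[M,W]=0$. The next statement is essentially contained in \cite{San07,BF}. We give the proof because we need its quantitative part.

\begin{Proposition}\label{prop:verif}
{\rm (i)} If $Y$ is a bounded solution of \eqref{forward} with $(\alpha,Z)\in\Zc_A$, $dt\otimes\P$-a.e., then the profile is a {\rm PPE} with continuation payoff $Y$.

\noindent{\rm (ii)} The continuation payoff of an $\eps$-equilibrium solves \eqref{forward} for some $(Z,M)$ such that
\begin{equation}\label{regret}
\E\bigg[\int_0^Sre^{-rt}\sqrt{\Delta^i(\alpha_t,Z_t)}\,dt\bigg]\le\sqrt{\eps e^{cS}},\quad\mbox{for all }i\mbox{ and }S>0.
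\end{equation}
\end{Proposition}

\begin{proof}
Let $Y$ solve \eqref{forward}, let $\beta$ be a deviation of player $i$, and set
\begin{equation}\label{G}
G_t:=e^{-rt}\Lambda^\beta_tY^i_t+\int_0^tre^{-rs}\Lambda^\beta_sg^i(\beta_s,\alpha_s^{-i})ds.
\end{equation}
By It\^o's formula, $G-\int_0^\cdot re^{-rs}\Lambda_s^\beta\delta_sds$ is a local martingale, where
$$
\delta:=g^i(\beta,\alpha^{-i})-g^i(\alpha)+Z^i\big(\mu(\beta,\alpha^{-i})-\mu(\alpha)\big).
$$
If $Y$ is bounded, then $\sup_{t\le S}|G_t|$ is integrable for each $S$. If in addition $\delta$ has constant sign, localization and monotone convergence give
\begin{equation}\label{gain}
J_t^i(\beta)-Y_t^i=\E\bigg[\int_t^\infty re^{-r(s-t)}\frac{\Lambda_s^\beta}{\Lambda_t^\beta}\,\delta_sds\,\bigg|\,\Fc_t\bigg].
\end{equation}
In case (i) we have $\delta\le0$ for every $\beta$, and $\delta=0$ for $\beta=\alpha^i$, which proves the claim.

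In case (ii), equation \eqref{forward} follows from the Kunita--Watanabe decomposition of the bounded martingale $e^{-rt}Y_t+\int_0^tre^{-rs}g(\alpha_s)ds$. By measurable selection, there is a deviation with $\delta=\Delta^i(\alpha,Z)$. Then \eqref{gain} gives $\E\int_0^\infty re^{-rt}\Lambda^\beta_t\Delta^i(\alpha_t,Z_t)dt\le\eps$, and \eqref{regret} follows from \eqref{moments} and the Cauchy--Schwarz inequality.
\end{proof}

For our constructions we work on the Wiener space of a $(d+1)$-dimensional Brownian motion $(W,B)$, where the scalar component $B$ serves as public randomization.

\begin{Definition}\label{def:restricted}
A restricted control is an adapted right-continuous process $u=(\alpha,Z,\sigma)$ with values in $\Zc_A\times\R^N$, which a.s. changes value finitely many times on each bounded interval. It is elementary if it takes finitely many values and can change only at finitely many deterministic times. For $y\in\R^N$, the restricted contract $Y^{y,u}$ is the solution of
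\begin{equation}\label{Yu}
dY_t=r\big(Y_t-g(\alpha_t)\big)dt+rZ_tdW_t+\sigma_tdB_t,\qquad Y_0=y.
\end{equation}
\end{Definition}

By Proposition \ref{prop:verif}, $y\in\Ec$ as soon as some $Y^{y,u}$ is bounded. We regard elementary controls as non-anticipative Borel functions of the path of $(W,B)$. The stochastic integrals in \eqref{Yu} are then finite sums, and $Y^{y,u}$ is defined path by path. Notice also that
\begin{equation}\label{flow}
Y_t^{y,u}-Y_t^{y',u}=e^{rt}(y-y').
\end{equation}

\subsection{The Hamiltonian and the main result}

For a non-negative symmetric $N\times N$ matrix $R$, let
$$
Q(R,z):=\sup_{q\in\R^{N\times d}}\{2q\!:\!z-q\!:\!Rq\}=\inf\big\{|\zeta|^2:\ R^{1/2}\zeta=z\big\}.
$$
This is finite exactly when the columns of $z$ lie in the range of $R$, and equals $R^{-1}\!:\!zz^\top$ when $R$ is invertible. With $\sup\emptyset=-\infty$, the Hamiltonian is
\begin{equation}\label{H}
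H_C(p,R):=\sup_{(a,z)\in\Zc_C}\Big\{p\cdot g(a)-\frac r2Q(R,z)\Big\}.
\end{equation}
The function $Q$ is lower semicontinuous and non-increasing in $R$, and $|z|^2\le|R|\,Q(R,z)$ whenever it is finite. Hence $H_C$ is upper semicontinuous and non-decreasing in $R$, and the supremum is attained when it is finite.

\begin{Definition}\label{def:sub}
A non-empty compact convex set $K\subset\R^N$ is a $C$-subsolution if
\begin{equation}\label{ineq}
h_K(p)\le H_C\big(p,D^2h_K(p)\big)\quad\mbox{for almost every }p\in\R^N.
\end{equation}
We denote by $K(C)$ the closed convex hull of the union of all $C$-subsolutions.
\end{Definition}

Since $Q\ge0$, every $C$-subsolution is contained in $\conv g(C)$. Lemma \ref{lem:largest} below shows that $K(C)$, if non-empty, is the largest $C$-subsolution. We now set $A_0:=A$ and
\begin{equation}\label{iteration}
K_j:=K(A_j),\qquad A_{j+1}:=\big\{a\in A_j:\ g(a)\in\aff K_j\big\},\qquad K^\star:=K_N.
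\end{equation}
The affine hulls decrease. If $\aff K_j=\aff K_{j-1}$, with the convention $\aff K_{-1}=\R^N$, then $A_{j+1}=A_j$ and both sequences are constant from $j$ on. Counting dimensions, we see that
\begin{equation}\label{stable}
K^\star=\emptyset\qquad\mbox{or}\qquad g(A_N)\subset\aff K^\star.
\end{equation}

\begin{Theorem}\label{th:main}
For every game as in Section \ref{sec:model} and every $r>0$,
$$
\ri K^\star\subset\Ec\subset K^\star,\qquad\mbox{and}\qquad\Ec^{\rm ap}=K_0.
$$
In particular, the closure of $\Ec$ is $K^\star$. Moreover, every $y\in\ri K^\star$ is the payoff of a {\rm PPE} given by a restricted contract which never leaves $\ri K^\star$.
\end{Theorem}

\begin{Remark}
(i) If $K_0$ has non-empty interior, then $K^\star=K_0$. The same holds in any dimension when the players' deviations move the signal in linearly independent directions, see Proposition \ref{prop:indep}.

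(ii) For finite action sets, \eqref{ineq} is an equality for $K^\star$ almost everywhere on the set where $D^2h_{K^\star}$ has its maximal rank $N-1$, see Proposition \ref{prop:equality}.

(iii) The form of the theorem cannot be improved in general. Section \ref{sec:example} gives a finite game with $\Ec\ne K^\star$, and one with $K^\star\ne K_0$.
\end{Remark}

\section{Equilibrium payoffs lie in a subsolution}\label{sec:upper}

\subsection{From support functions to test functions}

For $\varphi\in C^2(\R^N)$, set
$$
\Lc^{a,z}\varphi(y):=D\varphi(y)\cdot\big(y-g(a)\big)+\frac r2D^2\varphi(y)\!:\!zz^\top,\qquad
\Lc_C\varphi:=\inf_{(a,z)\in\Zc_C}\Lc^{a,z}\varphi.
$$
We call $\varphi$ a {\it test function} if $D^2\varphi$ is everywhere positive definite. In that case
\begin{equation}\label{LH}
\Lc_C\varphi(y)=D\varphi(y)\cdot y-H_C\big(D\varphi(y),D^2\varphi(y)^{-1}\big).
\end{equation}
If $\Zc_C\neq\emptyset$, the infimum is attained. Moreover, $(p,\Gamma)\longmapsto H_C(p,\Gamma^{-1})$ is then finite and convex, hence continuous, on $\{\Gamma>0\}$.

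\begin{Lemma}\label{lem:test}
A non-empty compact convex set $K$ is a $C$-subsolution if and only if $\Lc_C\varphi(w)\le0$ for every test function $\varphi$ and every maximizer $w$ of $\varphi$ on $K$. It suffices to check this when the maximizer is unique.
\end{Lemma}

\begin{proof}
Both conditions fail if $\Zc_C=\emptyset$, so assume otherwise, and write $h:=h_K$.

Suppose \eqref{ineq} holds. Let $w$ maximize $\varphi$ on $K$, and put $p:=D\varphi(w)$ and $\Gamma:=D^2\varphi(w)$. The function $E(x):=\varphi(x)-\varphi(w)-p\cdot(x-w)$ is bounded below on $K$ by a positive multiple of $|x-w|^2$, and $p\cdot(x-w)\le-E(x)$ on $K$. Thus $h(p)=p\cdot w$, and
$$
h(p+q)-w\cdot(p+q)\le\max_{x\in K}\{q\cdot(x-w)-E(x)\}\le\tfrac12q\cdot\Gamma^{-1}q+o(|q|^2),
$$
because the maximum is attained at distance $O(|q|)$ from $w$. For $\eps>0$, the semiconvex function $h(p+q)-w\cdot q-\frac12q\cdot(\Gamma^{-1}+\eps I)q$ therefore has a strict local maximum at $q=0$. Jensen's lemma gives points $p_n\to p$ at which \eqref{ineq} holds and $D^2h(p_n)\le\Gamma^{-1}+\eps I$. By monotonicity and upper semicontinuity of $H_C$, letting $n\to\infty$ and $\eps\to0$ gives $h(p)\le H_C(p,\Gamma^{-1})$. By \eqref{LH}, this says $\Lc_C\varphi(w)\le0$.

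Conversely, let $h$ have a second order expansion at $p$, with gradient $w$ and matrix $R$. Then $w\in K$ and $h(p)=p\cdot w$. Given $\eps>0$, since $h$ is Lipschitz, there is $k>0$ such that
$$
h(p+q)-w\cdot(p+q)\le\chi(q):=\tfrac12q\cdot(R+\eps I)q+k|q|^4,\quad q\in\R^N.
$$
The convex conjugate $\chi^*$ is a test function. It vanishes at $0$ with its gradient, and $D^2\chi^*(0)=(R+\eps I)^{-1}$. For $x\in K$ we have $(x-w)\cdot(p+q)\le\chi(q)$ for all $q$, that is,
$$
\varphi(x):=p\cdot(x-w)+\chi^*(x-w)\le0=\varphi(w).
$$
Hence $h(p)\le H_C(p,R+\eps I)$, and we let $\eps\to0$.

For the last claim, replace $\varphi$ by $\varphi-\eps\xi$, where $\xi$ is smooth, compactly supported, and equal to $|\cdot-w|^2$ near $K$. For small $\eps$ this is a test function with unique maximizer $w$, and we conclude by continuity.
\end{proof}

\begin{Lemma}\label{lem:largest}
If $K(C)\neq\emptyset$, it is a $C$-subsolution.
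\end{Lemma}

\begin{proof}
Let a test function $\varphi$ have the unique maximizer $w$ on $K(C)$. By convexity of $\varphi$, there are $C$-subsolutions $K^n$ and maximizers $w_n$ of $\varphi$ on $K^n$ with $\varphi(w_n)\to\varphi(w)$. Then $w_n\to w$, and $\Lc_C\varphi(w)=\lim_n\Lc_C\varphi(w_n)\le0$.
\end{proof}

For a linear subspace $V\subset\R^N$, let $\Zc_C^V$ be the set of $(a,z)\in\Zc_C$ such that the columns of $z$ lie in $V$.

\begin{Lemma}\label{lem:max}
Let $K\subset V$ be a $C$-subsolution. Then $\Zc_C^V\ne\emptyset$. If $\psi\in C^2(\R^N)$ is convex, $\kappa>0$, and $\Lc^{a,z}\psi\ge\kappa\psi$ on $K$ for all $(a,z)\in\Zc_C^V$, then $\psi\le0$ on $K$.
\end{Lemma}

\begin{proof}
For any convex $\psi\in C^2(\R^N)$ and $\delta>0$, let $w$ maximize $\varphi:=\psi+\delta|\cdot|^2$ on $K$. Let $\pi$ be the orthogonal projection on $V^\perp$. For each $k$, the point $w$ also maximizes $\varphi+k|\pi\cdot|^2$, so there is $(a_k,z_k)\in\Zc_C$ with
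$$
\Lc^{a_k,z_k}\varphi(w)+rk|\pi z_k|^2\le0.
$$
As $D^2\varphi(w)>0$, the sequence $(z_k)$ is bounded. Any limit point $(a,z)$ belongs to $\Zc_C^V$ and satisfies $\Lc^{a,z}\varphi(w)\le0$. It follows that $\Lc^{a,z}\psi(w)\le2\delta L^2$. Under the assumption on $\psi$, we get $\max_K\psi\le\psi(w)+\delta L^2\le(1+2/\kappa)\delta L^2$, and $\delta$ is arbitrary.
\end{proof}

\subsection{Occupation measures}

We pass to the limit in equilibria through their occupation measures, a standard device in stochastic control \cite{FV} which is also used for repeated games by Sugaya and Wolitzky \cite{SW}. Consider an $\eps$-equilibrium with payoff $y_0$, and let $m$ be the law of $(Y,\alpha,Z)$ under $re^{-rt}dt\otimes\P$. For convex $\psi\in C^2(\R^N)$, It\^o's formula and $[M,W]=0$ show that
$$
e^{-rt}\psi(Y_t)+\int_0^tre^{-rs}\big(\psi-\Lc^{\alpha_s,Z_s}\psi\big)(Y_s)ds
$$
is a local submartingale. It is bounded above. By Fatou's lemma and Jensen's inequality,
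\begin{equation}\label{occupation}
\psi(y_0)\le\int\big(\psi-\Lc^{a,z}\psi\big)(y)\,m(dy,da,dz).
\end{equation}

\begin{Proposition}\label{prop:upper}
Let $C\subset A$ be closed.

\noindent{\rm (i)} If $y_0$ is a limit of payoffs of $\eps_n$-equilibria whose actions lie in $C$ a.e., with $\eps_n\to0$, then $y_0\in K(C)$.

\noindent{\rm (ii)} If a {\rm PPE} satisfies $\alpha\in C$ a.e., then $g(\alpha)\in\aff K(C)$ a.e.
\end{Proposition}

\begin{proof}
(i) Let $m_n$ be the occupation measures. Taking $\psi=|\cdot|^2$ in \eqref{occupation} bounds $\int|z|^2dm_n$ uniformly in $n$, so a subsequence converges weakly to a probability measure $m$. By \eqref{regret}, $\int1\wedge\sqrt{\Delta^i}\,dm\le e^{-rS}$ for every $S$. Hence $m$ is carried by $\conv g(A)\times\Zc_C$. The integrand in \eqref{occupation} is continuous and bounded above, so \eqref{occupation} holds for $y_0$ and $m$.

Let $K$ be the convex hull of the compact support of the first marginal of $m$. For each $p$, the function $\psi(y)=((p\cdot y-h_K(p))^+)^3$ vanishes on $K$ together with its first two derivatives. So \eqref{occupation} gives $\psi(y_0)\le0$, and $y_0\in K$.

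It remains to show that $K$ is a $C$-subsolution. Otherwise, some test function $\varphi$ has a unique maximizer $w$ on $K$, with $\Lc_C\varphi(w)>0$. By continuity there is $\eta>0$ such that $\Lc_C\varphi\ge\eta$ on $K\cap\{\varphi\ge\varphi(w)-\eta\}$. Set $f:=(\varphi-\varphi(w)+\eta)^+$ and $\psi:=f^3$. Then $\psi$ is convex and $C^2$, and on $K\times\Zc_C$,
$$
\psi-\Lc^{a,z}\psi\le f^3-3f^2\Lc^{a,z}\varphi\le-2\eta f^2.
$$
The point $w$ is extreme in $K$, so it lies in the support of the first marginal, and $f(w)>0$. The right-hand side of \eqref{occupation} is therefore negative, while $\psi(y_0)\ge0$. This is a contradiction.

(ii) Apply the above to a constant sequence. We get $Y\in K\subset K(C)$ a.e., hence at all times by right-continuity. If an affine function $\ell$ vanishes on $K(C)$, then $\ell(Y)\equiv0$. Its drift in \eqref{forward}, which is $-r\ell(g(\alpha))$, must then vanish a.e.
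\end{proof}

\section{Construction of equilibria}\label{sec:lower}

\subsection{An auxiliary Principal's problem}

We let a Principal choose an elementary contract so as to minimize the discounted distance from the promised payoffs to $K$. Studying viability through such a value function is the idea of \cite{BPQR}. The smoothing in Step 2 is the one of Fleming and Vermes \cite{FV} and Krylov \cite{Kry}. It needs no bound on the controls here, because the diffusion coefficient in \eqref{Yu} does not depend on the state.

\begin{Proposition}\label{prop:approx}
Let $K$ be a $C$-subsolution, and let $V$ be a linear subspace containing $g(C)$. For all $y\in K$, $S>0$ and $\eta>0$, there is an elementary control $u$ with values in $\Zc_C^V\times V$ such that
$$
\P\Big[\sup_{t\le S}d_K(Y_t^{y,u})\ge\eta\Big]\le\eta.
$$
\end{Proposition}

\begin{proof}
We have $K\subset V$, and $\Zc_C^V\ne\emptyset$ by Lemma \ref{lem:max}. For $y\in V$, define
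$$
v(y):=\inf_uJ^P(y,u),\qquad J^P(y,u):=\E\bigg[\int_0^\infty e^{-2rt}d_K(Y_t^{y,u})dt\bigg],
$$
where $u$ ranges over the elementary controls with values in $\Zc_C^V\times V$. The process $Y^{y,u}$ stays in $V$, and $\E|Y_t^{y,u}|=O(e^{rt})$. By \eqref{flow}, the functions $J^P(\cdot,u)$ and $v$ are finite and $1/r$-Lipschitz.

\vspace{0.5em}
{\it Step 1:} For a constant control $u=(a,z,\sigma)$ and $t>0$, we claim that
\begin{equation}\label{DPP}
v(y)\le\E\bigg[\int_0^te^{-2rs}d_K(Y_s^{y,u})ds+e^{-2rt}v(Y_t^{y,u})\bigg].
\end{equation}
Split the ball of radius $1/\delta$ in $V$ into finitely many Borel cells of diameter at most $\delta$. In each cell, choose a point and a $\delta$-optimal control for it. This control is $(1+2/r)\delta$-optimal on the whole cell. Use $u$ until time $t$. Then use the control of the cell containing $Y_t^{y,u}$, applied to the increments of $(W,B)$ after $t$, or keep $u$ if $Y_t^{y,u}$ is outside the ball. The resulting control is elementary. Since $J^P(\cdot,u)$ has linear growth, letting $\delta\to0$ proves \eqref{DPP}.

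\vspace{0.5em}
{\it Step 2:} Let $v_\eps$ be the convolution of $v$ with a smooth probability density on $V$ supported in the ball of radius $\eps$. Its first and second derivatives are bounded. For $x\in V$ with $|x|\le\eps$, \eqref{flow} gives
$$
v(Y_t^{y-x,u})\le v(Y_t^{y,u}-x)+\frac\eps r(e^{rt}-1),\qquad d_K(Y_s^{y-x,u})\le d_K(Y_s^{y,u})+\eps e^{rs}.
$$
Write \eqref{DPP} at $y-x$, use these bounds, and integrate in $x$. Then apply It\^o's formula, divide by $t$, and let $t\to0$. Extending $v_\eps$ to $\R^N$ by orthogonal projection on $V$, we obtain
$$
2rv_\eps\le d_K+2\eps+r\Lc^{a,z}v_\eps+\tfrac12\sigma\cdot D^2v_\eps\,\sigma\quad\mbox{on }V,
$$
for all $(a,z)\in\Zc_C^V$ and $\sigma\in V$. Since $\sigma$ can be arbitrarily large, $v_\eps$ is convex. Taking $\sigma=0$, we see that $\psi:=v_\eps-\eps/r$ satisfies $\Lc^{a,z}\psi\ge2\psi$ on $K$. By Lemma \ref{lem:max}, $v_\eps\le\eps/r$ on $K$. Hence $v=0$ on $K$.

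\vspace{0.5em}
{\it Step 3:} Let $y\in K$, write $Y:=Y^{y,u}$, and set $\theta:=\inf\{t:d_K(Y_t)\ge\eta\}$. Choose $s_0>0$ with $(2L+\eta)(e^{rs_0}-1)\le\eta/2$. Since $u$ is bounded, \eqref{Yu} shows that on $\{\theta\le S\}$,
$$
\big|\E[Y_{\theta+s}|\Fc_\theta]-Y_\theta\big|\le(2L+\eta)(e^{rs}-1)\le\eta/2,\quad s\le s_0.
$$
As $d_K$ is convex and $1$-Lipschitz, $\E[d_K(Y_{\theta+s})|\Fc_\theta]\ge\eta/2$ on that event. Therefore
$$
J^P(y,u)\ge\tfrac12\eta s_0e^{-2r(S+s_0)}\,\P[\theta\le S].
$$
The constant does not depend on $u$, so the result follows from $v(y)=0$.
\end{proof}

\subsection{Rescaling a contract}

Brownian scaling is used in \cite{BF} to compare games with different parameters. We use it within a single game. The point of the next statement is that $T$ does not depend on the distance from $y$ to the boundary.

\begin{Proposition}\label{prop:scale}
Let $K$ be a $C$-subsolution with $0\in\ri K$ and $g(C)\subset V:=\aff K\ne\{0\}$. There is $T>0$ with the following property. For every $y\in\ri K$, there are an elementary control $u$, a stopping time $\tau\le T$, and a neighborhood $O$ of $y$ in $V$, such that
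$$
\P[\tau=T]\ge\tfrac12,\qquad\mbox{and}\qquad Y_t^{y',u}\in\ri K\ \mbox{ for all }t\le\tau\mbox{ and }y'\in O.
$$
\end{Proposition}

\begin{proof}
Let $\rho\in(0,L]$ be such that $K$ contains the ball of $V$ with center $0$ and radius $\rho$. Define $T$ by $e^{rT}-1=\rho/(32L)$. Given $y$, choose $\lambda\in[\frac12,1)$ with $y/\lambda\in K$, and set $\eta:=(1-\lambda)\rho/4$. By convexity,
\begin{equation}\label{margin}
x\in V\ \mbox{ and }\ d_{\lambda K}(x)<4\eta\quad\Longrightarrow\quad x\in\ri K.
\end{equation}
The process $(\bar W_s,\bar B_s):=\lambda^{-1}(W_{\lambda^2s},B_{\lambda^2s})$ is a Brownian motion. Apply Proposition \ref{prop:approx} to it. We get an elementary control $\bar u$ with values in $\Zc_C^V\times V$, whose contract $\bar Y$, started from $y/\lambda$, satisfies
$$
\P[\theta>4T]\ge\tfrac12,\quad\mbox{where }\theta:=\inf\{s:d_K(\bar Y_s)\ge\eta\}.
$$
Set $u_t=(\alpha_t,Z_t,\sigma_t):=\bar u_{t/\lambda^2}$ and $\tau:=T\wedge\lambda^2\theta$. These are an elementary control and a stopping time for $(W,B)$, and $\P[\tau=T]\ge\frac12$. The process $\widehat Y_t:=\lambda\bar Y_{t/\lambda^2}$ starts from $y$ and solves
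$$
d\widehat Y_t=\frac r\lambda\big(\bar Y_{t/\lambda^2}-g(\alpha_t)\big)dt+rZ_tdW_t+\sigma_tdB_t.
$$
It has the same martingale part as $Y^{y,u}$. Thus $\xi:=Y^{y,u}-\widehat Y$ solves
$$
\dot\xi_t=r\xi_t+r(\lambda-\lambda^{-1})\bar Y_{t/\lambda^2}+r(\lambda^{-1}-1)g(\alpha_t),\qquad\xi_0=0.
$$
For $t\le\tau$ we have $|\bar Y_{t/\lambda^2}|\le2L$. Also, $\lambda^{-1}-\lambda\le3(1-\lambda)$ and $\lambda^{-1}-1\le2(1-\lambda)$. Hence
$$
|\xi_t|\le8L(1-\lambda)(e^{rT}-1)=\eta,\qquad d_{\lambda K}(\widehat Y_t)\le\eta,\qquad t\le\tau.
$$
Let $O:=\{y'\in V:|y'-y|<\eta e^{-rT}\}$. By \eqref{flow}, $d_{\lambda K}(Y_t^{y',u})\le3\eta$ for $y'\in O$ and $t\le\tau$. We conclude by \eqref{margin}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

{\it Step 1: upper bounds.} Proposition \ref{prop:upper} (i) gives $\Ec^{\rm ap}\subset K_0$. By part (ii) and induction, every PPE has its actions in $A_j$ a.e., for all $j$. Part (i), with $C=A_N$ and a constant sequence, then gives $\Ec\subset K^\star$.

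\vspace{0.5em}
\noindent{\it Step 2: exact equilibria.} Assume $K^\star\neq\emptyset$. Subtracting a constant vector from $g$ translates all payoff sets and subsolutions, and leaves $\Zc_A$ unchanged. We may thus assume $0\in\ri K^\star$. By \eqref{stable}, $g(A_N)\subset V:=\aff K^\star$. If $V=\{0\}$, Lemma \ref{lem:max} provides a stage Nash equilibrium with payoff $0$, and we repeat it forever.

Otherwise, Proposition \ref{prop:scale} applies to $K^\star$ with $C=A_N$. Cover $\ri K^\star$ by countably many of its neighborhoods $O_k$, with associated pairs $(u^k,\tau^k)$. Fix $y\in\ri K^\star$, and put $T_0:=0$ and $Y_0:=y$. Suppose that the control has been defined up to a stopping time $T_n$, with $Y_{T_n}\in\ri K^\star$. Let $k$ be the first index with $Y_{T_n}\in O_k$. Evaluate $u^k$ and $\tau^k$ on the increments of $(W,B)$ after $T_n$, and use $u^k$ until $T_{n+1}:=T_n+\tau^k$. Then $Y$ stays in $\ri K^\star$ on $[T_n,T_{n+1}]$, and by the strong Markov property,
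$$
\P\big[T_{n+1}-T_n=T\,\big|\,\Fc_{T_n}\big]\ge\tfrac12.
$$
By the conditional Borel--Cantelli lemma, $T_n\to\infty$ a.s. We have thus defined a restricted control $u$ on $[0,\infty)$ such that $Y^{y,u}$ never leaves $\ri K^\star$. By Proposition \ref{prop:verif} (i), it gives a PPE with payoff $y$. Finally, on each successive interval of constancy the action is known in advance, so $W$ can be recovered from $X$. The strategies are therefore functions of $(X,B)$.

\vspace{0.5em}
\noindent{\it Step 3: approximate equilibria.} Let $y\in K_0$, $S>0$ and $\eta\in(0,1)$. Take $u=(\alpha,Z,\sigma)$ from Proposition \ref{prop:approx}, with $C=A$ and $V=\R^N$. Let $\tau$ be the minimum of $S$ and the first time at which $d_{K_0}(Y^{y,u})\ge\eta$. For a deviation $\beta$ of player $i$, define $G$ by \eqref{G} with $Y=Y^{y,u}$. Since $Z$ enforces $\alpha$ and $|Y|\le L+1$ on $[0,\tau]$, we have $\E[G_\tau]\le y^i$, with equality for $\beta=\alpha^i$. Moreover, by \eqref{moments},
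$$
\big|\E[J_0^i(\beta)]-\E[G_\tau]\big|\le(2L+1)\E\big[e^{-r\tau}\Lambda^\beta_\tau\big]\le(2L+1)\Big(e^{-rS}+\sqrt{\eta e^{cS}}\Big)=:\eps.
$$
So $\alpha$ is a $2\eps$-equilibrium whose payoff is within $\eps$ of $y$ in each coordinate. Taking $S$ large and then $\eta$ small shows that $y\in\Ec^{\rm ap}$.\qed

\section{Special cases and examples}\label{sec:special}

\subsection{Identifiable deviations}

Let $\Mc^i(a)\subset\R^d$ be the span of the vectors $\mu(b,a^{-i})-\mu(a)$, $b\in A^i$. The regret $\Delta^i(a,z)$ depends on $z$ only through the restriction of $z^i$ to $\Mc^i(a)$. For $N=2$, the assumption of the next result is the pairwise identifiability of \cite{San07}.

\begin{Proposition}\label{prop:indep}
If the sum $\Mc^1(a)+\dots+\Mc^N(a)$ is direct for every $a$, then $K^\star=K_0$. In particular, $\Ec^{\rm ap}$ is the closure of $\Ec$.
\end{Proposition}

\begin{proof}
We may assume that $K_0\ne\emptyset$ and $0\in\ri K_0$. Let $V:=\aff K_0$. The range of $D^2h_{K_0}$ lies in $V$, so only pairs in $\Zc_A^V$ contribute to \eqref{ineq}. It is thus enough to show that $g(a)\in V$ for every $(a,z)\in\Zc_A^V$, for then $K_0$ is an $A_1$-subsolution.

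Suppose that $e:=g(a)\notin V$. We enlarge $K_0$ by a flat cap. Choose $\rho>0$ with $U:=\{x\in V:|x|\le\rho\}\subset K_0$, and for small $\kappa>0$ set
$$
\Theta(x):=x+\frac\kappa2(\rho^2-|x|^2)e,\quad x\in U.
$$
Let $\Pi_i$ be a projection onto $\Mc^i(a)$ which vanishes on $\Mc^j(a)$ for $j\ne i$. Let $\mathcal I$ be the set of players $i$ for which there is $v_i\in V$ with $v_i^i=1$. For $i\notin\mathcal I$ we have $z^i=0$. Define
$$
\zeta(x):=\sum_{i\in\mathcal I}\frac{v_i\,z^i\Pi_i}{1-\kappa(x\cdot v_i)e^i},\qquad\tilde z(x):=D\Theta(x)\zeta(x)=(I-\kappa ex^\top)\zeta(x).
$$
The matrix $\zeta(x)$ has columns in $V$ and is bounded uniformly for $x\in U$ and small $\kappa$. For every $j$, the rows $\tilde z^j(x)$ and $z^j$ agree on $\Mc^j(a)$. So $\tilde z(x)$ enforces $a$.

We check that $K':=\conv(K_0\cup\Theta(U))$ is an $A$-subsolution. Let $w$ maximize a test function $\varphi$ on $K'$. If $w\in K_0$, then $\Lc_A\varphi(w)\le0$. Otherwise, since $w$ is extreme, $w=\Theta(x)$ with $|x|<\rho$. Put $p:=D\varphi(w)$. From $\varphi(w)\ge\varphi(x)$ and convexity we get $p\cdot e\ge0$. The first and second order conditions for $\varphi\circ\Theta$ at $x$ give
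$$
p\cdot x=\kappa|x|^2\,p\cdot e,\qquad D^2\varphi(w)\!:\!\tilde z(x)\tilde z(x)^\top\le\kappa|\zeta(x)|^2\,p\cdot e.
$$
Hence $\Lc^{a,\tilde z(x)}\varphi(w)\le\big(\kappa\rho^2+\frac r2\kappa|\zeta(x)|^2-1\big)p\cdot e\le0$, for $\kappa$ small independently of $\varphi$. By Lemma \ref{lem:test}, $K'\subset K_0$. This contradicts $\Theta(0)\notin V$.
\end{proof}

Suppose now that the spaces $\Mc^i(a)$ are mutually orthogonal, with orthogonal projections $\Pi_i$, and let $c^i(a):=\inf\{|z^i|:\Delta^i(a,z)=0\}\in[0,\infty]$. With the convention $0/0=0$, we have
\begin{equation}\label{product}
H_A(p,R)=\sup_{a\in A}\bigg\{p\cdot g(a)-\frac r2\sum_{i=1}^N\frac{c^i(a)^2}{R^{ii}}\bigg\}.
\end{equation}
Indeed, if $z=R^{1/2}\zeta$ enforces $a$, then $c^i(a)^2\le|z^i\Pi_i|^2\le R^{ii}|\zeta\Pi_i|^2$, and $\sum_i|\zeta\Pi_i|^2\le|\zeta|^2$. Conversely, suppose that the sum in \eqref{product} is finite. Let $\phi^i=\phi^i\Pi_i$ be a row attaining $c^i(a)$, and let $(e_i)$ be the canonical basis. Then $\zeta=\sum_{i:c^i(a)>0}R^{1/2}e_i\phi^i/R^{ii}$ gives an enforcing matrix and achieves equality. Together with Theorem \ref{th:main} and Proposition \ref{prop:indep}, this proves the characterization \eqref{intro}.

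\begin{Example}[Prisoner's dilemma with $N$ players]
Let $A^i=\{0,1\}$, $\mu(a)=a$, and $g^i(a)=b\sum_{j\ne i}a^j-a^i$ with $b>0$. Then $c^i(a)=a^i$, and $h_\Ec$ is the largest support function such that, almost everywhere,
$$
h(p)\le\sum_{i=1}^N\bigg(b\sum_{j\ne i}p^j-p^i-\frac r{2\,\partial^2_{ii}h(p)}\bigg)^+.
$$
\end{Example}

\subsection{Finite action sets: the optimality equation of Sannikov \cite{San07}}

By homogeneity, $D^2h_K(p)p=0$. For $|p|=1$, the remaining eigenvalues of $D^2h_K(p)$ are the principal radii of curvature of $K$ at the point with normal $p$.

\begin{Proposition}\label{prop:equality}
Let $A$ be finite, $K(C)\ne\emptyset$, and $h:=h_{K(C)}$. Then
\begin{equation}\label{equation}
h(p)=H_C\big(p,D^2h(p)\big)
\end{equation}
for almost every $p$ at which $D^2h(p)$ has rank $N-1$. If $N=2$, it holds for almost every $p$.
\end{Proposition}

\begin{proof}
For each $a$, the enforcing matrices form a polyhedron. For each of its faces $F$, consider the linear system $z\in\aff F$, $z^\top p=0$. For $p$ outside a null cone, the matrices and the augmented matrices of these finitely many systems have locally constant rank, since their minors are polynomials in $p$. Fix such a $p$, and let $z$ enforce $a$ with $z^\top p=0$. Take the face containing $z$ in its relative interior. Its system remains solvable near $p$, and its solution set varies continuously. Hence
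\begin{equation}\label{lsc}
\mbox{for $x$ near $p$, there is $z(x)$ enforcing $a$, with $z(x)^\top x=0$ and $z(x)\to z$ as $x\to p$.}
\end{equation}

Assume further that $|p|=1$, and that $h$ has a second order expansion at $p$ with gradient $w$ and matrix $R$ of rank $N-1$. Suppose that $h(p)<p\cdot g(a)-\frac r2Q(R,z)$ for some $(a,z)\in\Zc_C$. Then $z^\top p=0$. For small $\eps>0$, the matrix $R_\eps:=R-2\eps(I-pp^\top)$ is positive definite on $p^\perp$, and the strict inequality holds with $R_\eps$ in place of $R$. For $s>0$, define on $\{p\cdot x>0\}$ the convex homogeneous function
$$
\phi(x):=w\cdot x+s\,p\cdot x+\frac{x\cdot R_\eps x}{2\,p\cdot x}.
$$
Its Hessian does not depend on $s$, has range $x^\perp$, and equals $R_\eps$ at $p$. By \eqref{lsc} and homogeneity, for all small $\theta$ and $s$ we have $\phi\le H_C(\cdot,D^2\phi)$ on the cone
$$
O:=\{t(p+q):\ t>0,\ q\perp p,\ |q|<\theta\}.
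$$
For small $\theta$, the expansion of $h$ gives $(h-\phi)(p+q)\ge\eps|q|^2/2-s$ when $q\perp p$ and $|q|\le\theta$. Take $s<\eps\theta^2/2$, so that $\phi<h$ near $\partial O\setminus\{0\}$.

Let $\tilde h:=\max(h,\phi)$ on $O$, and $\tilde h:=h$ elsewhere. This function is continuous, positively homogeneous, and locally convex away from $0$. As $N\ge2$, it is convex, hence a support function. Almost everywhere, $D^2\tilde h\ge D^2h$ on $\{\tilde h=h\}$ and $D^2\tilde h\ge D^2\phi$ on $O\cap\{\tilde h=\phi\}$. So $\tilde h$ satisfies \eqref{ineq}, and $\tilde h(p)>h(p)$ contradicts the definition of $K(C)$.

If $N=2$, the remaining case is $D^2h(p)=0$. Now $H_C(p,0)$ is the supremum of $p\cdot g(a)$ over the stage Nash equilibria $a\in C$. Each such $\{g(a)\}$ is a $C$-subsolution, so $H_C(p,0)\le h(p)$.
\end{proof}

Let $N=2$, let $p$ be a unit normal and $\mathbf t$ a unit tangent vector at a boundary point $w$. If $D^2h(p)=\mathbf t\mathbf t^\top/\kappa$ with curvature $\kappa\in(0,\infty)$, then $Q(D^2h(p),\mathbf t\phi)=\kappa|\phi|^2$ for every row $\phi$. When $h(p)$ exceeds the value of every stage Nash payoff in the direction $p$, equation \eqref{equation} becomes
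$$
\kappa=\max\bigg\{\frac{2\,p\cdot(g(a)-w)}{r|\phi|^2}:\ (a,\mathbf t\phi)\in\Zc_C,\ \phi\ne0\bigg\}.
$$
This is the optimality equation of \cite{San07}, obtained here for almost every such normal without identifiability.

\subsection{A payoff set which is not closed}\label{sec:example}

Under the assumptions of \cite{San07}, the two-player payoff set is closed. We now show that closedness cannot be added to Theorem \ref{th:main}.

\begin{Proposition}\label{prop:example}
There are two games with three players and finite action sets such that, for every $r>0$, $\Ec$ is not closed in the first, and $K^\star\neq K_0$ in the second.
\end{Proposition}

\begin{proof}
{\it Step 1: the game.} Consider five projects with payoffs
$$
\gamma_1=(1,0,0),\quad\gamma_2=(-1,0,0),\quad\gamma_3=(0,1,1),\quad\gamma_4=(0,1,-1),\quad\gamma_5=(0,-1,-1),
$$
and set $c_3=c_4=1$, $c_1=c_2=c_5=0$. Player 1 names a project $k$ and chooses $e\in\{0,1\}$. Player 2 names a project $l$. Player 3 chooses $s\in\{-1,0,1\}$. The signal is scalar, with drift $\mu=s-e$, and
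$$
g^1=\gamma_l^1+c_le-\1_{k\ne l},\qquad g^2=\gamma_k^2+\1_{k\ne l}\big(2\cdot\1_{(e,s)\ne(0,0)}-1\big),\qquad g^3=\gamma_k^3.
$$
If $k\ne l$, player 1 has a profitable deviation which does not affect $\mu$. If $k=l$ and $(e,s)\neq(0,0)$, player 2 has one. So only the profiles $a_k:=((k,0),k,0)$ can be enforced. They satisfy $g(a_k)=\gamma_k$, and
$$
z\mbox{ enforces }a_k\quad\Longleftrightarrow\quad z^1\ge c_k\ \mbox{ and }\ z^3=0.
$$
Let $C:=\{a_1,a_2,a_3,a_4\}$.

\vspace{0.5em}
{\it Step 2: $K(C)\subset\{y^3=0\}$.} For $\eps>0$, let $p:=(\eps,0,\pm1)$, $x:=p\cdot y-\eps$, and $\psi(y):=(x^+)^n$ with $n\ge3$. For $(a,z)\in\Zc_C$ and $x>0$,
$$
\Lc^{a,z}\psi=nx^{n-1}p\cdot(y-g(a))+\frac r2n(n-1)x^{n-2}\eps^2(z^1)^2.
$$
For $a_1$ and $a_2$ we have $p\cdot(y-g(a))\ge x$, so $\Lc^{a,z}\psi\ge\psi$. For $a_3$ and $a_4$ we have $z^1\ge1$, so the same holds on $\conv g(C)$ when $n$ is large. For $x\le0$ both sides vanish. By Lemma \ref{lem:max}, $p\cdot y\le\eps$ on $K(C)$, and we let $\eps\to0$.

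\vspace{0.5em}
{\it Step 3: a subsolution.} Define
$$
\phi(x):=e^{-x^2/r}+\frac{2x}r\int_0^xe^{-t^2/r}dt,\qquad f:=1-\frac\phi{\phi(1)}.
$$
The function $f$ is even and strictly concave, with $f(\pm1)=0<f(0)$ and $f-1=xf'+\frac r2f''$. Let $K$ be the convex hull of the arc $\{(x,f(x),0):|x|\le1\}$, and let $w$ maximize a test function $\varphi$ on $K$. Then $w$ lies on the arc. If $w=\gamma_k$ with $k\in\{1,2\}$, then $\Lc^{a_k,0}\varphi(w)=0$. Otherwise $w=(x,f(x),0)$ with $|x|<1$. With $\Phi(x):=\varphi(x,f(x),0)$ and $z:=(1,f'(x),0)^\top$, the equation for $f$ gives
$$
\tfrac12\big(\Lc^{a_3,z}\varphi+\Lc^{a_4,z}\varphi\big)(w)=x\Phi'(x)+\tfrac r2\Phi''(x)\le0.
$$
So $K$ is a $C$-subsolution. The set $K_0$ contains $K$ and the stage Nash payoff $\gamma_5$, so it has non-empty interior. By Theorem \ref{th:main}, the point $y_0:=(0,f(0),0)$ lies in the closure of $\Ec$.

\vspace{0.5em}
{\it Step 4: $y_0\notin\Ec$.} The function $\psi(y):=y^2-f(y^1)$ is convex, $\psi(y_0)=0$, and
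$$
\big(\Lc^{a_k,z}\psi-\psi\big)(y)=f(y^1)+f'(y^1)(\gamma_k^1-y^1)-\gamma_k^2-\frac r2f''(y^1)(z^1)^2.
$$
Let $z$ enforce $a_k$. For $k\in\{3,4\}$, this expression equals $\frac r2|f''(y^1)|((z^1)^2-1)\ge0$. For the other projects, concavity bounds it below by $f(\gamma_k^1)-\gamma_k^2$, which is zero for $k\in\{1,2\}$ and positive for $k=5$. By \eqref{occupation}, a PPE with payoff $y_0$ has its actions in $C$ a.e. By Step 2 and Proposition \ref{prop:upper} (ii), it then uses only $a_1$ and $a_2$. The payoff of player 2 is thus $0$, whereas $y_0^2=f(0)>0$.

\vspace{0.5em}
For the second game, delete project 5. Then $K_0=K(C)$ contains $y_0$, and its affine hull is $\{y^3=0\}$. The enforceable profiles in $A_1$ are $a_1$ and $a_2$, so $K^\star$ is the segment $[\gamma_1,\gamma_2]$.
\end{proof}

\section{Conclusions}\label{sec:concl}

We have characterized the closure and the relative interior of the PPE payoff set of a Brownian repeated game, for any number of players, any discount rate and any drift of the signal. The method treats continuation payoffs as forward contracts, solves an auxiliary Principal's problem, and rescales its nearly optimal contracts so that the promises stay feasible with probability one. Boundary payoffs need not be attained. We have not decided whether they are attained when there are three or more players and deviations are identifiable as in Proposition \ref{prop:indep}. Games with Poisson signals or with a payoff-relevant state are not covered either, since the rescaling changes the size of the jumps and the speed of the state.

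\end{document}
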